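\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\def\qed{\hfill \rule{4pt}{7pt}}
\def\pf{\noindent {\it Proof. }}

\begin{document}

\title{The Kelmans-Seymour conjecture: a short proof}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Kelmans-Seymour conjecture asserts that a subdivision of $K_5$ can be found in every 5-connected nonplanar graph. He, Wang and Yu settled it in a series of four papers, building on two papers of Ma and Yu. We give a short proof that uses no result from those papers. Its ingredients are a greedy ordering of vertices, the two paths theorem, and one discharging argument.

\bigskip
AMS Subject Classification: 05C10, 05C40, 05C83

Keywords: $K_5$-subdivision, fan, maximum adjacency ordering, two paths theorem, discharging.
\end{abstract}

\section{Introduction}

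We write $TK$ for a subdivision of a graph $K$. By Kuratowski's theorem, a nonplanar graph contains $TK_5$ or $TK_{3,3}$. It is natural to ask when the first alternative can be guaranteed. Mader \cite{Ma98} showed that $3n-5$ edges on $n\ge 3$ vertices suffice, as Dirac had conjectured. In the 1970s, Seymour and Kelmans each proposed that 5-connectivity suffices for a nonplanar graph.

Ma and Yu \cite{MY10,MY13} proved this for graphs containing $K_4^-$, that is, $K_4$ less an edge. Aigner-Horev \cite{AH12} treated apex graphs, and Kawarabayashi, Ma and Yu \cite{KMY15} treated graphs containing $K_{2,3}$. The full conjecture was proved by He, Wang and Yu \cite{HWY}. Our purpose is to give a short proof of their theorem.

\begin{theo}\label{main}
If $G$ is a $5$-connected nonplanar graph, then $G$ contains $TK_5$.
\end{theo}

Like \cite{Ma98,HWY}, we enlarge a connected set $M$ as far as possible, and then study the rest of the graph. The difficulty in this approach is that a $TK_5$ in $G/M$ need not lift to $G$, since the contracted vertex may have degree four in it. In \cite{HWY}, $G/M$ is kept 5-connected, and the lifting is achieved by a long analysis of cuts and of copies of $K_4^-$.

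We impose no connectivity on $G/M$. Instead we restrict the order in which $M$ grows: whenever possible, the next vertex has two neighbors in $M$. Then $M$ can supply the fifth branch vertex for any $TK_4$ in $G-M$ whose branch vertices have enough neighbors in $M$. We grow $M$ for as long as $G-M$ retains a suitable witness of nonplanarity. When the process stops, such a $TK_4$ is present unless $G$ has a planar part with few vertices of small degree on its boundary. In that part, discharging finds a wheel that extends to a $TK_5$.

Several of these ideas have a history. Our growth rule is a truncated form of the maximum adjacency ordering of Nagamochi and Ibaraki \cite{NI92}. Tracing paths backwards through such a process is in the spirit of Mader's reduction \cite{Ma73}, which Diwan \cite{Di20} applied to subdivisions. Completing a wheel in a planar part by two crossing paths is the method of \cite{MY10}. Discharging was used for this conjecture in \cite{KMY15,HWY}, and the vertices of degree five that it detects here go back to Lebesgue \cite{Le40}.

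Section 2 lists the classical results we need. Section 3 deals with the growth rule, and Section 4 with planar parts. In Section 5 we choose $M$ and study $G-M$. Theorem~\ref{main} is proved in Section 6, and Section 7 contains some remarks.

\medskip

Graphs are finite and simple. For $X\subseteq V(G)$, $N_G(X)$ is the set of vertices outside $X$ with a neighbor in $X$; we omit the subscript when the graph is $G$. The subpath of a path $P$ from $a$ to $b$ is $aPb$. A {\it fan} from $v$ to $a_1,\ldots,a_k$ consists of paths from $v$ to these distinct vertices, any two sharing only $v$.

A {\it skeleton} is a subdivision of a 3-connected graph. Its {\it branch vertices} are those of degree at least three, and its {\it segments} are the paths corresponding to the original edges. Two vertices of a plane graph are {\it cofacial} if some face is incident with both.

Given a cyclically ordered set $A$ of vertices, a {\it cross} on $A$ is a pair of disjoint paths with no internal vertex in $A$, whose four ends belong to $A$ and alternate in the cyclic order. These ends are its {\it feet}.

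\section{Previous results}

Besides the theorems of Menger and Kuratowski, we use three results. The first is the two paths theorem \cite{Se80,Th80}, in the form given in \cite[(2.4)]{RST93}.

\begin{lem}\label{twopaths}
Let $A$ be a cyclically ordered set of vertices in a graph $G$. Then one of the following holds:
\begin{itemize}
\item[$(i)$] $G$ has a cross on $A$.
\item[$(ii)$] Some nonempty $X\subseteq V(G)\setminus A$ has $|N(X)|\le 3$.
\item[$(iii)$] $G$ can be drawn in a closed disc without crossings, with $A$ on the boundary in the given order.
\end{itemize}
\end{lem}

The second is due to Perfect \cite{Pe68}.

\begin{lem}\label{perfect}
Let $A\subseteq V(G)$ and $v\in V(G)\setminus A$, and consider fans from $v$ to vertices of $A$ with no internal vertex in $A$. If one such fan has ends $a_1,\ldots,a_k$ and another has $n\ge k$ paths, then there is one with $n$ paths whose ends include $a_1,\ldots,a_k$.
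\end{lem}

The third collects standard facts about 3-connected planar graphs, due to Whitney and Tutte (see \cite{MT01}). We state them for subdivisions.

\begin{lem}\label{faces}
Let $K$ be a planar skeleton. Its facial cycles do not depend on the drawing, and the following hold.
\begin{itemize}
\item[$(i)$] If $C$ is a facial cycle, then $K-V(C)$ is connected and contains a neighbor of each branch vertex on $C$. A segment with two vertices on $C$ is contained in $C$.
\item[$(ii)$] Two facial cycles with at least two common vertices intersect in exactly one segment.
\item[$(iii)$] The facial cycles through a branch vertex $d$ form a subdivided wheel with hub $d$.
\end{itemize}
\end{lem}

\section{Greedy sets}

A nonempty set $M\subseteq V(G)$ is {\it greedy} if it has an ordering $v_1,\ldots,v_m$ such that, for $1\le i<m$ and $M_i:=\{v_1,\ldots,v_i\}$,
\begin{itemize}
\item $v_{i+1}$ has a neighbor in $M_i$, and
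\item if some vertex of $G-M_i$ has at least two neighbors in $M_i$, then so does $v_{i+1}$.
\end{itemize}
Each $M_i$ is then greedy and induces a connected subgraph.

\begin{lem}\label{hub}
Let $M$ be greedy, and let $a_1,a_2,a_3,a_4\in N(M)$ be distinct. Suppose that at least three of them have two or more neighbors in $M$. Then there is a fan from some vertex of $M$ to $a_1,a_2,a_3,a_4$ with all internal vertices in $M$.
\end{lem}

\pf We use induction on $m=|M|$; the hypothesis forces $m\ge2$. Let $v=v_m$, and let $v$ be adjacent to exactly $t$ of the $a_i$. If $t=0$, apply induction to $M_{m-1}$. If $t\ge3$, the fan can start at $v$, because $G[M]$ is connected. So let $t\in\{1,2\}$. Then some $a_i$ not adjacent to $v$ has two neighbors in $M_{m-1}$. Hence $v$ has two neighbors in $M_{m-1}$.

Suppose $t=1$, say $va_1\in E(G)$. Induction applies to $M_{m-1}$ and $v,a_2,a_3,a_4$, and we extend the resulting fan by the edge $va_1$.

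Now suppose $t=2$. We may assume that $v$ is adjacent to $a_1,a_2$, and that $a_3$ has two neighbors in $M_{m-1}$. Take the largest $k<m$ such that no vertex outside $M_k$ has two neighbors in $M_k$. Then $1\le k\le m-2$.

Let $B$ arise from $G[M]$ by contracting $M_k$ to one vertex. For $j\ge k+2$, the vertex $v_j$ has at least two neighbors in $M_{j-1}$, at most one of which is in $M_k$. So $B$ is built from an edge by repeatedly adding a vertex with at least two neighbors. Thus $B$ is 2-connected.

Likewise, $a_3$ has two neighbors in $B$ after the contraction. Choose distinct neighbors $b_3,b_4\in V(B-v)$ of $a_3,a_4$, respectively, and a fan in $B$ from $v$ to $b_3,b_4$. At most one of its paths uses the contracted vertex. As $G[M_k]$ is connected, we obtain a fan in $G$ from $v$ to $a_3,a_4$ through $M$. Add the edges $va_1$ and $va_2$. \qed

\section{Planar patches}

A {\it patch} in $G$ is a 2-connected induced subgraph $D$, drawn in the plane with outer cycle $C$, such that $G-V(D)$ is nonempty and connected, and no vertex of $D-V(C)$ has a neighbor outside $D$. The vertices of $D-V(C)$ are {\it inner}.

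Throughout this section, $G$ is 5-connected and nonplanar, and $D$ is a patch in $G$ with outer cycle $C$. A {\it face} means a bounded face of $D$, and a {\it $k$-face} is one of length $k$.

\begin{lem}\label{cross}
\begin{itemize}
\item[$(i)$] Let $\gamma$ be a simple closed curve made of edges of $D$ and arcs across faces. If $\gamma$ contains at most four vertices, then it encloses no vertex.
\item[$(ii)$] Let $F$ be a set of inner vertices, either a single vertex or the vertex set of an induced facial cycle. Suppose that edges leaving $F$ with a common end in $N(F)$ are consecutive around $F$, so that $N(F)$ is cyclically ordered. Let $Z$ consist of at most one inner vertex, not in $F$. Then $G-(F\cup Z)$ has a cross on $N(F)\setminus Z$.
\end{itemize}
\end{lem}

\pf Enclosed vertices are inner, so the vertices on $\gamma$ would separate them from $G-V(D)$. This gives $(i)$.

For $(ii)$, we first observe that $G-Z$ is nonplanar. Otherwise, draw the subgraph formed by $C$, $G-V(D)$ and the edges between them. The connected graph $G-V(D)$ lies on one side of $C$. Drawing $D$ on the other side shows that $G$ is planar, a contradiction.

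Now apply Lemma~\ref{twopaths} to $G-(F\cup Z)$ and $N(F)\setminus Z$. A set $X$ as in its second outcome has no neighbor in $F$ and at most four neighbors in $G$, contrary to 5-connectivity. In its third outcome, we could add $F$ outside the disc and obtain a plane drawing of $G-Z$. So the cross exists. \qed

\medskip

The next two lemmas describe local configurations that force $TK_5$.

\begin{lem}\label{square}
Let $h$ be an inner vertex. Suppose all faces at $h$ are triangles, except possibly for one $4$-face whose vertex opposite to $h$ is inner. Then $G$ contains $TK_5$.
\end{lem}

\pf Let $Z$ consist of that opposite vertex if it exists, and let $Z=\emptyset$ otherwise. By Lemma~\ref{cross}$(i)$, $Z\cap N(h)=\emptyset$. So the faces at $h$ give a cycle with vertex set $N(h)\cup Z$. Take a cross on $N(h)$ in $G-h-Z$, by Lemma~\ref{cross}$(ii)$. The cycle, the cross, and the edges from $h$ to the four feet form a $TK_5$. \qed

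\begin{lem}\label{pentagon}
Let $v_1v_3v_5v_7v_9v_1$ bound a $5$-face whose vertices are inner and have degree five. Suppose all other faces at $v_3,v_5,v_7,v_9$ are triangles. Let the neighbors of $v_1$ be $v_9,y_{10},y_1,y_2,v_3$ in cyclic order. Then $G$ contains $TK_5$ in each of the following cases:
\begin{itemize}
\item[$(a)$] One face at the edge $v_1y_1$ is a triangle, and the other is a triangle or a $4$-face whose vertex opposite to $v_1$ is inner.
\item[$(b)$] $y_1$ is inner.
\end{itemize}
\end{lem}

\pf Let $F=\{v_1,v_3,v_5,v_7,v_9\}$, and read indices modulo 10. Every edge of the pentagon lies on a triangular face. Hence we may name the neighbors of $v_m$ as $v_{m-2},y_{m-1},y_m,y_{m+1},v_{m+2}$ in cyclic order, for each odd $m$.

By Lemma~\ref{cross}$(i)$, the pentagon is induced, and two of its vertices have a common neighbor outside $F$ only if they form a triangular face with it. So $y_1,\ldots,y_{10}$ are distinct and make up $N(F)$. Moreover, $y_2y_3\ldots y_{10}$ is a path.

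In case $(a)$, let $Z$ consist of the vertex opposite to $v_1$ if there is a 4-face, and let $Z=\emptyset$ otherwise. By Lemma~\ref{cross}$(i)$, $Z$ is disjoint from $F\cup N(F)$. Thus $y_1y_2\ldots y_{10}y_1$ is a cycle, with one edge possibly subdivided by $Z$; we treat the subdivided edge as an edge. In case $(b)$, let $Z=\{y_1\}$. In both cases, take a cross on $N(F)\setminus Z$ in $G-(F\cup Z)$.

Suppose the feet are written as $y_{s'},y_s,y_t,y_{t'}$ with $s'<s<t<t'<s'+10$, and $m$ is an odd integer with
\[
m-2\le s\le m\le t\le m+2. \tag{$*$}
\]
Such an $m$ exists whenever $t-s\le3$. Consider the wheel with hub $v_m$ and rim
\[
v_{m-2}\,y_{m-1}\,y_m\,y_{m+1}\,v_{m+2}\,v_{m+4}\,v_{m+6}\,v_{m-2}.
\]
Join the rim to $y_t$ and $y_{t'}$ as follows.
\begin{itemize}
\item For $y_t$, use the trivial path if $t\le m+1$, and the edge $y_{m+1}y_{m+2}$ if $t=m+2$.
\item For $y_{t'}$, use the trivial path if $t'=m+1$, the edge $v_{m+2}y_{m+2}$ if $t'=m+2$, and the path $v_{m+2}y_{m+3}\ldots y_{t'}$ if $t'\ge m+3$.
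\end{itemize}
Join the rim to $y_s$ and $y_{s'}$ by the mirror image of these rules. The four paths are disjoint, and each meets the wheel only in its first vertex. These first vertices are neighbors of $v_m$, and they occur on the rim in the same order as the feet. So the rim, four spokes, the four paths and the cross form a $TK_5$, provided that the edges used are present.

In case $(a)$ they are all present. Since the four gaps between the feet sum to 10, we can arrange $t-s\le2$, and we are done.

In case $(b)$ it suffices to satisfy $(*)$ in such a way that neither the wheel nor the four paths use $y_1$. Let the feet have indices $2\le t_1<t_2<t_3<t_4\le10$.
\begin{itemize}
\item If $t_3-t_2\le3$, take $(s',s,t,t')=(t_1,t_2,t_3,t_4)$.
\item If $t_3-t_2\ge4$ and $t_4\ge9$, then $t_3\ge7$. Take $(s',s,t,t')=(t_2,t_3,t_4,t_1+10)$ and $m=9$. The path to $y_{t'}$ begins with $v_1y_2$.
\item Otherwise $(t_1,t_2,t_3,t_4)=(2,3,7,8)$. Take $(s',s,t,t')=(-2,2,3,7)$ and $m=3$. The path to $y_{s'}$ is $v_1y_{10}y_9y_8$. \qed
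\end{itemize}

We now prove the only result of this section that is needed later.

\begin{lem}\label{patch}
If $\sum_{v\in V(C)}(4-d_D(v))\le5$, then $G$ contains $TK_5$.
\end{lem}

\pf Suppose $G$ has no $TK_5$. Writing $|f|$ for the length of a face $f$, Euler's formula gives
\[
\sum_{v\ \mathrm{inner}}(6-d_D(v))+\sum_{v\in V(C)}(4-d_D(v))=6+\sum_f(2|f|-6).
\]
Inner vertices have degree at least five. Hence the number of inner vertices of degree five exceeds $\sum_f(2|f|-6)$. Give each of these vertices one unit of charge.

Call a face at such a vertex $v$ {\it safe for $v$} if it has length at least six, or is a 5-face with a vertex on $C$, or is a 4-face whose vertex opposite to $v$ lies on $C$. By Lemma~\ref{square}, $v$ lies on a nontriangular face. It sends away its charge by the first rule that applies.
\begin{itemize}
\item[(R1)] If some face is safe for $v$, then $v$ sends 1 to one such face.
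\item[(R2)] If $v$ lies on just one nontriangular face, then $v$ sends 1 to it. By Lemma~\ref{square}, this is a 5-face.
\item[(R3)] Otherwise $v$ sends $1/2$ to each of two shortest nontriangular faces at $v$.
\end{itemize}

Some face $f$ receives more than $2|f|-6$. Triangles receive nothing, and $|f|\le 2|f|-6$ when $|f|\ge6$. A 4-face receives at most 1 from each pair of opposite vertices: either one of the pair is on $C$ and sends nothing, or each sends it at most $1/2$.

So $f$ is a 5-face and receives more than 4. All five of its vertices send charge to it, and hence are inner and have degree five. Thus none of them uses (R1), and at least four use (R2).

Name the vertices as in Lemma~\ref{pentagon}, with $v_3,v_5,v_7,v_9$ using (R2). By case $(b)$ of that lemma, $y_1\in V(C)$. No face is safe for $v_1$. So each face at the edge $v_1y_1$ is a triangle or a 4-face whose vertex opposite to $v_1$ is inner. They are not both 4-faces, since then $v_1$ would send nothing to $f$, by (R3). Hence case $(a)$ of Lemma~\ref{pentagon} applies, a contradiction. \qed

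\section{A maximal greedy set}

In this section and the next, $G$ is a 5-connected nonplanar graph with no $TK_5$.

Let $M$ be greedy and let $K\subseteq G-M$ be a skeleton. A vertex of $K$ is {\it exposed} if it has a neighbor in the component of $G-V(K)$ containing $M$. We call $K$ {\it twisted} (with respect to $M$) if it has no plane drawing with all exposed vertices on one facial cycle.

For any vertex $v$, the set $\{v\}$ is greedy and $G-v$ is twisted with respect to it, because $G$ is nonplanar. Hence we may fix a largest greedy set $M$ such that $G-M$ contains a twisted skeleton. Put
\[
H=G-M,\qquad S=N(M),\qquad U=\{v\in S: v \mbox{ has at least two neighbors in } M\}.
\]
Let $U^*=U$ if $U\ne\emptyset$, and $U^*=S$ otherwise. Note that every vertex of degree at most three in $H$ belongs to $U$.

\begin{lem}\label{basic}
\begin{itemize}
\item[$(i)$] No $TK_4$ in $H$ has all its branch vertices in $S$ and three of them in $U$.
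\item[$(ii)$] Every twisted skeleton in $H$ contains $U^*$.
\end{itemize}
\end{lem}

\pf Lemma~\ref{hub} would extend a $TK_4$ as in $(i)$ to a $TK_5$.

For $(ii)$, suppose a twisted skeleton $K$ misses $u\in U^*$. The set $M\cup\{u\}$ is greedy and lies in one component of $G-V(K)$. So $K$ is twisted with respect to $M\cup\{u\}$, contrary to the choice of $M$. \qed

\medskip

Let $u\in U^*$, let $X$ be a nonempty subset of $V(H)\setminus(U\cup\{u\})$, and write $\partial X=N_H(X)\setminus\{u\}$. We call $X$ a {\it pocket for $u$} if either $|\partial X|\le1$, or $\partial X$ consists of two vertices joined by a path in $H-u-X$. In particular, a nonempty subset of $V(H)\setminus U$ is a pocket if it has at most two neighbors in $H$ and one of them is in $U$.

\begin{lem}\label{pocket}
There is no pocket. Consequently, $|U|\ge2$.
\end{lem}

\pf The second statement follows from the first: if $|U|\le1$, then $V(H)\setminus\{u\}$ is a pocket for any $u\in U^*$.

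Suppose $X$ is a minimal pocket for some $u\in U^*$, and let $D=G[X\cup\partial X]$. If $\partial X=\{p,q\}$ with $p,q$ distinct and nonadjacent, let $Q$ be a $p$-$q$ path in $H-u-X$, and put $J=D+pq$ and $K=D\cup Q$. Otherwise put $J=K=D$. Thus $K$ is a subdivision of $J$.

Call a vertex of $X$ {\it shared} if it lies in $S$ and is adjacent to $u$. Since $X\cap U=\emptyset$,
\begin{itemize}
\item[(1)] every vertex of $X$ has degree at least three in $D$, and at least four unless it is shared.
\end{itemize}
We also have
\begin{itemize}
\item[(2)] $J$ is 3-connected, and $G-V(D)$ is connected.
\end{itemize}
Indeed, $|V(J)|\ge4$ by (1). Suppose a minimum cut $A$ of $J$ has at most two vertices. As $\partial X$ is a clique of $J$, some component $X'$ of $J-A$ misses $\partial X$, and $X'$ is a proper subset of $X$. If $|A|=2$, another component provides a path between the vertices of $A$, in which we may replace $pq$ by $Q$ if necessary. So $X'$ is a smaller pocket, a contradiction. Finally, a component of $G-V(D)$ not containing $M\cup\{u\}$ would have all its neighbors in $\partial X$, which is impossible. This proves (2).

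The skeleton $K$ misses $u$, so it is not twisted. Draw it with all exposed vertices on its outer cycle $C$. These include all vertices of $X$ with a neighbor outside $D$.

\medskip
{\it Case} 1. $K=D$.

By (2), $D$ is a patch. Each vertex of $\partial X$ has degree at least three in $D$. So by (1) and Lemma~\ref{patch}, there are four shared vertices $a,b,c,e$, in this order on $C$. Join $a$ to $c$ through $D-V(C)$, using Lemma~\ref{faces}$(i)$, and join $b$ to $e$ through $M$. Together with $C$ and the edges $ua,ub,uc,ue$, these paths form a $TK_5$, a contradiction.

\medskip
{\it Case} 2. $K=D\cup Q$.

Since $G-V(D)$ is connected, some internal vertex of the segment $Q$ is exposed. Hence $C=P\cup Q$ for a $p$-$q$ path $P$ in $D$. Let $P'\cup Q$ be the other facial cycle containing $Q$. Then $D$ is a patch with outer cycle $P\cup P'$.

The path $P'$ has an internal vertex. Its internal vertices are not on $C$, so they have degree at least five in $D$. Also, $p$ and $q$ have degree at least two in $D$. If $\beta$ vertices are shared, then (1) and Lemma~\ref{patch} give $2+2-1+\beta\ge6$. So there are three shared vertices $a,b,c$, with $p,a,b,c,q$ in this order on $P$. In particular, every minimal pocket for $u$ contains a neighbor of $u$.

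Let $L$ be an $a$-$c$ path through $K-V(C)$. Then $aPc$, $L$ and the edges $ua,ub,uc$ form a $TK_4$ with all four branch vertices in $S$. It is twisted and its vertices lie in $X\cup\{u\}$. Hence $U\subseteq\{u\}$, by Lemma~\ref{basic}$(ii)$.

Let $Y$ be the vertex set of the component of $H-\{p,q,u\}$ containing the interior of $Q$. It is disjoint from $X$. If $u$ had no neighbor in $Y$, then $Y$ would be a pocket for $u$, because of the path $P$. It would contain a minimal pocket with no neighbor of $u$, which we have just excluded.

So each of $p,q,u$ has a neighbor in $Y$, and some $e\in Y$ has a fan to $p,q,u$ through $Y$. Apply 5-connectivity and Lemma~\ref{perfect} with $A=M\cup\{p,q,u\}$. We obtain a fan from $e$ to $p,q,u$ and a vertex of $M$, with all internal vertices in $Y$. Extend three of its paths by $pPa$, by $qPc$, and by a path through $M$ to $b$, respectively. This is a fan from $e$ to $a,b,c,u$, and with the above $TK_4$ it forms a $TK_5$, a contradiction. \qed

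\begin{lem}\label{skeleton}
$H$ is a skeleton.
\end{lem}

\pf Let $K\subseteq H$ be twisted, so that $U\subseteq V(K)$. Let $B$ be the block of $H$ containing $K$. A component of $H-V(B)$ would be a pocket, so $H$ is 2-connected.

Let $H_1,H_2$ be edge-disjoint subgraphs with union $H$, each having an edge, and with exactly two common vertices $p,q$. We show that one of them is a path. This suffices: on suppressing the vertices of degree two, we see that $H$ is then a cycle, a union of three paths between two vertices, or a skeleton, and $H$ contains $K$.

As $K$ is a skeleton, we may assume that its edges in $H_2$, if any, form a $p$-$q$ path $Q_0$. We claim that
\begin{itemize}
\item[(1)] every $p$-$q$ path $Q$ in $H_2$ contains $U\cap V(H_2)$.
\end{itemize}
Suppose $Q$ misses $w\in U\cap V(H_2)$. Then $w\in V(K)\setminus\{p,q\}$, so $Q_0$ exists. Let $K'$ be obtained from $K$ by replacing $Q_0$ with $Q$. Since $K'$ misses $w$, it has a facial cycle $C$ containing all its exposed vertices.

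The component of $H-V(K')$ containing $w$ has at least two neighbors on $Q$, and they are exposed. By Lemma~\ref{faces}$(i)$, $Q\subseteq C$. Moreover, $K$ and $K'$ have the same exposed vertices in $H_1-\{p,q\}$. So replacing $Q$ by $Q_0$ in $C$ shows that $K$ is not twisted. This contradiction proves (1).

\medskip

If $V(H_2)\subseteq U\cup\{p,q\}$, then by (1) every $p$-$q$ path in $H_2$ is spanning, and so $H_2$ is a path. Otherwise let $X$ be a component of $H_2-(U\cup\{p,q\})$. Its neighbors in $H$ all lie on a $p$-$q$ path in $H_2$. If there were three, we could bypass the middle one through $X$, contrary to (1). So there are exactly two, and neither is in $U$, as $X$ is not a pocket. Thus they are $p$ and $q$, and (1) gives $U\cap V(H_2)=\emptyset$.

Since $X$ is not a pocket for any $u\in U$, every $p$-$q$ path in $H_1$ contains $U$. Take such a path, and let $u_1,u_2$ be its first and last vertices in $U$. The component of $H-U$ containing $X\cup\{p,q\}$ has no neighbor in $U$ other than $u_1,u_2$, since such a neighbor would let us bypass $u_1$ or $u_2$. So this component is a pocket, a contradiction. \qed

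\section{Proof of Theorem~\ref{main}}

Suppose the theorem fails for $G$, and keep the notation of Section 5. Recall that $|U|\ge2$ and that every twisted skeleton in $H$ contains $U$.

\medskip
{\it Case} 1. $H$ is nonplanar.

Then $H$ contains a subdivision $K$ of $K_{3,3}$, with classes $\{a_1,a_2,a_3\}$ and $\{b_1,b_2,b_3\}$. It is twisted, so $U\subseteq V(K)$.

Suppose a vertex of $U$ is internal to a segment, say the one from $a_3$ to $b_3$. Deleting the interior of that segment leaves a $TK_4$ in which $a_3$ and $b_3$ are exposed. They are internal to disjoint segments of this $TK_4$, so it is twisted. But it misses a vertex of $U$. Hence $U$ consists of branch vertices of $K$, and we may assume $a_3\in U$.

Let $Y_i$ be the component of $K-\{a_1,a_2,a_3\}$ containing $b_i$. Let $P_i$ be the $a_1$-$a_2$ path through $Y_i$. We claim that
\begin{itemize}
\item[(1)] $Y_1,Y_2,Y_3$ lie in different components of $H-\{a_1,a_2,a_3\}$.
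\end{itemize}
Otherwise, by symmetry, there is a path $P$ in $H-\{a_1,a_2,a_3\}-V(Y_3)$ from $P_1$ to $P_2$, internally disjoint from $P_1\cup P_2$. Then $K'=P_1\cup P_2\cup P_3\cup P$ is a $TK_4$ missing $a_3$. Following the three segments of $K$ from $a_3$ until they meet $K'$, we find an exposed vertex of $K'$ in each $Y_i$. The one in $Y_3$ is $b_3$. The facial cycles of $K'$ through $b_3$ are $P_1\cup P_3$ and $P_2\cup P_3$, which miss $Y_2$ and $Y_1$, respectively. So $K'$ is twisted, a contradiction. This proves (1).

By Lemma~\ref{pocket}, none of the three components in (1) is a pocket for $a_3$. So each contains a vertex of $U$, and hence $b_1,b_2,b_3\in U$. Interchanging the two classes gives $a_1,a_2,a_3\in U$. Now any $TK_4$ in $K$ contradicts Lemma~\ref{basic}$(i)$.

\medskip
{\it Case} 2. $H$ is planar.

By Lemma~\ref{skeleton}, $H$ is a skeleton; fix a plane drawing of it. No facial cycle contains $S$. Otherwise $G/M$ would be planar, and no skeleton in $H$ could be twisted. We first show that
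\begin{itemize}
\item[(2)] if a branch vertex $d$ of $H$ lies in $S$, or is an end of a segment with an internal vertex, then $d$ is cofacial with every $u\in U$.
\end{itemize}
Let $W$ be the subdivided wheel formed by the facial cycles through $d$, and suppose $u\notin V(W)$. Then $W$ is not twisted. Either $d$ or an internal vertex of a spoke lies in $S$ and is exposed. So all exposed vertices of $W$ lie on a facial cycle $C$ of $H$ through $d$.

All neighbors in $H$ of the component of $H-V(W)$ containing $u$ are exposed. So this component is also a component of $H-V(C)$. But $H-V(C)$ is connected and contains a neighbor of $d$, by Lemma~\ref{faces}$(i)$. This contradiction proves (2).

\begin{itemize}
\item[(3)] Every vertex of $U$ is cofacial with every vertex of $S$.
\end{itemize}
By (2), we need only consider two vertices $u,u'$ of degree two in $H$. Suppose they are not cofacial. Let $u$ lie on facial cycles $C_1,C_2$ and on a segment with ends $p,q$. Define $C_1',C_2',p',q'$ similarly for $u'$.

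By (2), each of $p,q$ lies on $C_1'$ or $C_2'$. By Lemma~\ref{faces}$(i)$, neither cycle contains both. So we may assume $p\in C_1'$ and $q\in C_2'$, and likewise $p'\in C_1$ and $q'\in C_2$. It follows that $p,q,p',q'$ are distinct.

Each $C_i\cap C_j'$ contains two of these four vertices, so it is a segment between them, by Lemma~\ref{faces}$(ii)$. Thus the four cycles form a $TK_4$ whose faces are all faces of $H$, and this $TK_4$ is $H$ itself. Its branch vertices have degree three and so lie in $U$, contrary to Lemma~\ref{basic}$(i)$. This proves (3).

\medskip

At most one facial cycle contains $U$. For otherwise $U$ lies in one segment and includes its interior, so that $V(H)\setminus U$ is a pocket. Hence we can choose $d\in S$, with $d\notin U$ unless $S=U$, such that
\[
R:=U\cup\{d\}\ \mbox{ is contained in no facial cycle.}
\]
By (3), the vertices of $R$ are pairwise cofacial. As $H$ contains a $TK_4$, Lemma~\ref{basic}$(i)$ shows that $V(H)\ne R$. Let $X$ be the vertex set of a component of $H-R$. Then
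\begin{itemize}
\item[(4)] $|N_H(X)|\ge4$.
\end{itemize}
If $S=U$, then $X$ has no neighbor in $M$, and (4) follows from 5-connectivity. So let $d\notin U$, and suppose $|N_H(X)|\le3$. Note that $d$ and the vertices of $X$ are branch vertices of $H$.

Assume first that $d\notin N_H(X)$. There are three internally disjoint paths in $H$ from $d$ to a vertex of $X$. They show that $N_H(X)=\{u,p,q\}\subseteq U$, and that $H-u-X$ has a $p$-$q$ path. So $X$ is a pocket for $u$, a contradiction.

Hence $N_H(X)\subseteq\{d,u,p\}$ for some distinct $u,p\in U$. As $X\cup\{d\}$ is not a pocket, $d$ has a neighbor in $H$ outside $X\cup\{u,p\}$. Take a shortest path from this neighbor to $\{u,p\}$ in the connected graph $H-d$. It avoids $X$, and by symmetry we may assume it ends at $p$. Then $H-u-X$ has a $d$-$p$ path, and again $X$ is a pocket for $u$. This proves (4).

\medskip

By (4), $H$ contains a tree with four leaves $w_1,w_2,w_3,w_4\in R$ and all other vertices in $X$. Number the leaves in their cyclic order around the tree. Let $f$ be a face incident with $w_1$ and $w_3$. The $w_1$-$w_3$ path of the tree and an arc across $f$ form a simple closed curve $\gamma$ separating $w_2$ from $w_4$.

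Each vertex of $R\setminus\{w_1,w_3\}$ is separated by $\gamma$ from one of $w_2,w_4$, and is cofacial with that vertex. The only face meeting both sides of $\gamma$ is $f$. Therefore all of $R$ lies on the boundary of $f$, contrary to the choice of $R$. \qed

\section{Concluding remarks}

The proof treats graphs with and without $K_4^-$ alike, so the cases settled in \cite{MY10,MY13,AH12,KMY15} are consequences of it. K\'ezdy and McGuinness \cite{KM91} showed that a minimal counterexample to Dirac's conjecture is 5-connected. Thus Mader's theorem \cite{Ma98} follows as well.

Mader \cite{Ma98} also conjectured that minimum degree five forces $K_4^-$ or $TK_5$, with no assumption on connectivity. Lemma~\ref{hub} needs no such assumption and may be useful for that problem. However, Sections 4, 5 and 6 do use the connectivity of $G$, so the argument given here does not settle it.

\end{document}
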